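# Universal cycles on Brauer–Severi bundles and cubic threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a very general Brauer–Severi surface bundle over $\mathbb P^2$ with discriminant of degree $d\ge5$ has no universal codimension 2 cycle, and so is not stably rational. We also show that a very general cubic threefold has no universal codimension 2 cycle, which answers a question of Voisin. Both proofs lift a hypothetical universal cycle to $K$-theory. The first also uses a new obstruction coming from complete families of supersingular abelian varieties.

## 1. Introduction

Let $X$ be a smooth projective rationally connected complex variety, with intermediate Jacobian $J^3(X)$. A homomorphism from an abelian variety $A$ to $J^3(X)$ is *induced by a cycle* if it is the Abel–Jacobi map of a class in $CH^2(A\times X)$. We say that $X$ has a *universal cycle* if the identity of $J^3(X)$ is induced by a cycle. By Voisin [V13, V15],

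$$\text{stably rational}\Rightarrow\text{cohomological decomposition of the diagonal}\Rightarrow\text{universal cycle}.$$

### Previous results

Kresch and Tschinkel [KT], following the case of conic bundles [HKT], proved that a very general Brauer–Severi surface bundle over $\mathbb P^2$ with discriminant of degree $d\ge6$ is not stably rational. They degenerate the discriminant to a union of two plane curves of positive genus, which is impossible for $d=5$.

For conic bundles, the corresponding quintic case is the cubic threefold. Engel, de Gaay Fortman and Schreieder [EGFS] proved that a very general cubic threefold is not stably rational, by showing that the minimal class of its intermediate Jacobian is not algebraic. The criterion they use [V17] is specific to dimension three.

Voisin asked whether cubic threefolds have a universal cycle [V13, V22], and found nodal quartic double solids that have none [V15]. She recently showed that, for several very general Fano threefolds, $J^3$ is an isogeny factor of the intermediate Jacobian of every stably birational variety [V26].

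### New results

Let $D\subset\mathbb P^2$ be a smooth curve of degree $d$, and let $\pi:C\to D$ be a connected étale cyclic cover of degree 3. This cover is the residue of a unique class in $\mathrm{Br}\,\mathbb C(\mathbb P^2)$, which has index 3. Let $X\to\mathbb P^2$ be the smooth model of the corresponding Brauer–Severi surface described in §4. Let $P=JC/\pi^*JD$ be the Prym variety. It has dimension $d(d-3)$.

**Theorem A.** *Let $d\ge5$ and let $C\to D$ be very general. Then $X$ has no universal cycle, and so is not stably rational. Moreover, $P$ is an isogeny factor of $J^3(Y)$ for every smooth projective $Y$ stably birational to $X$. In particular $b_3(Y)\ge 2d(d-3)$.*

Stable irrationality is new for $d=5$. The other assertions are new for every $d$. The case $d=4$ is not decided here.

**Theorem B.** *Let $V$ be a smooth projective rationally connected threefold. Assume that $H^3(V,\mathbb Z)$ is torsion-free and that its Hodge group is the full symplectic group. If $V$ has a universal cycle, then all the classes $\theta^k/k!$ on $(J^3(V),\theta)$ are algebraic, and $V$ has a cohomological decomposition of the diagonal.*

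*Consequently, a very general cubic threefold has no universal cycle. The same holds for very general quartic threefolds and very general quartic and sextic double solids.*

The last two assertions use the known non-existence of cohomological decompositions, which for cubics is due to [EGFS].

The obstruction behind Theorem A also gives very simple abelian varieties that are not factors of Jacobians.

**Theorem C.** *Let $p$ be a prime, let $E_0,\dots,E_p$ be very general complex elliptic curves, and let $\eta_i\in E_i$ have order $p$. Then $(E_0\times\dots\times E_p)/\langle(\eta_0,\dots,\eta_p)\rangle$ is not a direct factor of a product of Jacobians.*

For $p=2$ this is a threefold. The examples of [EGFS, ES] at the prime $p$ have dimension at least $2p$. Theorems A and C do not depend on those papers.

Section 2 proves Theorem B. Section 3 constructs the obstruction and proves Theorem C. Sections 4–7 prove Theorem A.

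## 2. Proof of Theorem B

The argument imitates Mattuck's computation of the Chern classes of Picard bundles [Ma]. Put $J=J^3(V)$, $g=\dim J$ and $\gamma_k=\theta^k/k!$. Let $Z\in H^1(J,\mathbb Z)\otimes H^3(V,\mathbb Z)$ be the identity tensor. A universal cycle lifts to a class $z\in K_0(J\times V)$ whose Chern character has $H^1\otimes H^3$ component $Z$.

The cohomology of $V$ is torsion-free, and its even part is algebraic [V06]. So $K^0_{\rm top}(V)$ is spanned by algebraic classes, and the pairing $\chi(v\otimes v')$ on it is unimodular. Choose dual bases $v_i,v_i^*$ of algebraic classes, and replace $z$ by
$$z-\sum_i \mathrm{pr}_{J*}(z\otimes v_i^*)\boxtimes v_i .$$
Now $\mathrm{ch}(z)$ lies in $H^*(J)\otimes H^3(V)$. By the hypothesis on the Hodge group, the Hodge classes in this space are spanned by the $\gamma_kZ$ with $k<g$. Therefore
$$\mathrm{ch}(z)=uZ,\qquad u=1+\sum_{k=1}^{g-1}a_k\gamma_k,\qquad a_k\in\mathbb Q .$$

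The $a_k$ are integers. Indeed, the Chern character identifies $K^*_{\rm top}(J)$ with $H^*(J,\mathbb Z)$, and $K^1_{\rm top}(V)$ with $H^3(V,\mathbb Z)$. So $\mathrm{ch}(z)$ is integral by the Künneth formula. Each $\gamma_kZ$ with $k<g$ is indivisible, as one sees in a symplectic basis.

Put $w=\mathrm{pr}_{J*}(\lambda^2z)\in K_0(J)$. We have $2\lambda^2z=z^2-\psi^2z$. The class $\mathrm{ch}(\psi^2z)$ has odd degree along $V$, so it contributes nothing to the pushforward. Since $\int_VZ^2=\pm2\theta$, Grothendieck–Riemann–Roch gives
$$\mathrm{ch}(w)=\pm\theta u^2 .$$

Suppose that $1\le k<g$ and $a_1=\dots=a_{k-1}=0$. Then $\mathrm{ch}_j(w)=0$ for $2\le j\le k$, so Newton's formulas give $c_k(w)=\pm\gamma_k$. Hence $\gamma_k$ is algebraic, and there is $y\in K_0(J)$ with $\mathrm{ch}(y)=\gamma_k+(\text{higher terms})$. Replacing $z$ by $(1-a_ky)z$ makes $a_k=0$ as well. By induction, every $\gamma_k$ is algebraic.

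By [V17, Theorem 4.1], a rationally connected threefold has a cohomological decomposition of the diagonal if and only if $H^3$ is torsion-free, a universal cycle exists, and $\gamma_{g-1}$ is algebraic. This proves the first assertion.

The very general threefolds listed in the theorem have torsion-free cohomology and full symplectic Hodge group. They have no cohomological decomposition of the diagonal: see [EGFS] for cubics, and [V26, Theorem 2.7] for the whole list. ∎

## 3. An obstruction in characteristic $p$

### 3.1. Linear abelian varieties

Let $G$ be an abelian scheme over a regular integral base $B$, with zero section $e$ and dual $\hat\pi:\hat G\to B$. Put
$$\Lambda_G=Le^*e_*\mathcal O_B .$$
Then $\mathcal H^{-i}(\Lambda_G)=\wedge^i\omega_G$, where $\omega_G=(\mathrm{Lie}\,G)^\vee$. The dual $\Lambda_G^\vee$ is the derived endomorphism complex of $e_*\mathcal O_B$.

A perfect complex $\mathcal K$ on $G\times_B\hat G$ defines an integral functor taking $e_*\mathcal O_B$ to $\mathcal K_0=\mathcal K|_{e\times\hat G}$. Composing with the trace gives a map
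$$\Phi_{\mathcal K}:\Lambda_G^\vee\to R\hat\pi_*R\mathcal End(\mathcal K_0)\to R\hat\pi_*\mathcal O_{\hat G},$$
compatible with base change. On cohomology it is
$$\Phi^i_{\mathcal K}(v_1\wedge\dots\wedge v_i)=\mathrm{tr}\big(\mathrm{ks}(v_1)\cdots \mathrm{ks}(v_i)\big),$$
where $\mathrm{ks}$ is the Kodaira–Spencer map of the family $\mathcal K$. We use three standard facts.

1. $\Phi^1_{\mathcal K}$ is the derivative of the homomorphism $\delta_{\mathcal K}:G\to G$ given by $x\mapsto\det\mathcal K_x\otimes\det\mathcal K_0^{-1}$.
2. For the Poincaré bundle $\mathcal P$, the map $\Phi_{\mathcal P}$ is an isomorphism.
3. Over $\mathbb C$, the map $\Phi^i_{\mathcal K}$ is a nonzero multiple of the component of $\mathrm{ch}(\mathcal K)$ in $H^{i,0}(G)\otimes H^{0,i}(\hat G)$. This follows from the expression of $\mathrm{ch}$ by the Atiyah class.

**Definition.** An abelian variety $G$ over an algebraically closed field is *$p$-linear* if there is a $\mathcal K$ such that $\delta_{\mathcal K}$ is an isogeny of degree prime to $p$, and $\Phi_{\mathcal K}^i=0$ for all $i\ge2$.

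**Lemma 3.1.** *Suppose that such a $\mathcal K$ exists over the generic point of $B$. Then every geometric fibre of $G$ is $p$-linear. If $B$ has characteristic $p$, there is also a map $\omega_G[1]\to\Lambda_G$ inducing the identity on $\mathcal H^{-1}$.*

*Proof.* Since $G\times_B\hat G$ is regular, $\mathcal K$ extends to a perfect complex on it. The degree of $\delta_{\mathcal K}$ is constant. For $i\ge2$, the $\Phi^i_{\mathcal K}$ are maps of vector bundles that vanish generically, so they vanish. This proves the first claim.

In characteristic $p$, the endomorphism $\Phi_{\mathcal P}^{-1}\Phi_{\mathcal K}$ of $\Lambda_G^\vee$ is invertible on $\mathcal H^1$ and zero on $\mathcal H^i$ for $i\ge2$. Its restriction to $\tau_{\le i}$ therefore factors through $\tau_{\le i-1}$ for $i\ge2$. So a high power of it factors through $\tau_{\le1}\Lambda_G^\vee$. This gives a map $\Lambda_G^\vee\to(\mathrm{Lie}\,G)[-1]$ that is invertible on $\mathcal H^1$. Compose with the inverse of that automorphism and dualize. ∎

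Applying the lemma to discrete valuation rings shows that $p$-linearity is preserved by specialization, including in mixed characteristic. By spreading out, it is also unchanged by extension of algebraically closed fields.

The possible non-splitting of the coherent cohomology of an abelian scheme in degree $p$ was studied by Petrov [Pe]. We need non-splitting that survives every extension of the base. For this we use Bhatt's theorem that projective toric varieties in characteristic $p$ are derived splinters [Bh]:

> If $B$ is a projective toric variety in characteristic $p$ and $\nu:B'\to B$ is proper and surjective, then $\mathcal O_B\to R\nu_*\mathcal O_{B'}$ has a left inverse.

### 3.2. Supersingular families

For a surjection of vector bundles $W\to N$ in characteristic $p$, let
$$K(W\to N)=[\wedge^pW\to\wedge^{p-1}W\otimes N\to\dots\to W\otimes S^{p-1}N]$$
be the truncated Koszul complex, placed in degrees $1-p,\dots,0$. Its only cohomology sheaves are
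$$\mathcal H^0=S^pN,\qquad \mathcal H^{1-p}=\wedge^p\ker(W\to N).$$
The Frobenius pullback $F^*N$ embeds in $S^pN$ by taking $p$-th powers.

Let $E$ be a supersingular elliptic curve over $k=\overline{\mathbb F}_p$, and put $T=\mathrm{Lie}\,E^n$. The Frobenius kernel of $E^n$ is $\alpha_p^n$. So every subbundle $L\subset T\otimes\mathcal O_B$ is the Lie algebra of a height one subgroup $\alpha(L)\subset E^n\times B$. The quotients are Moret-Bailly families; see [RS].

**Proposition 3.2.** *Let $B$ be a product of projective spaces over $k$. Suppose that the geometric generic fibre of $G=(E^n\times B)/\alpha(L)$ is $p$-linear. Then the inclusion $F^*L^\vee\subset S^pL^\vee$ lifts to a morphism*
$$F^*L^\vee\to K(T^\vee\to L^\vee)$$
*in the derived category of $B$.*

*Proof.* By flat base change along $E^n\times B\to G$, the complex $\Lambda_G$ is the derived restriction to the zero section of
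$$\mathcal O_{\alpha(L)}=\mathrm{Sym}(L^\vee)/(F^*L^\vee).$$
Choose local parameters on $E^n$ that restrict to the linear coordinates of $\alpha_p^n$. Their Koszul resolution gives
$$\Lambda_G=\wedge^\bullet T^\vee\otimes\mathrm{Sym}(L^\vee)/(F^*L^\vee).$$
This complex is graded by total weight. Its summand of weight $p$ is
$$\wedge^pT^\vee\to\dots\to T^\vee\otimes S^{p-1}L^\vee\to S^pL^\vee/F^*L^\vee ,$$
and this summand has $\mathcal H^{-1}=F^*L^\vee$.

By de Jong's theorem, there is a smooth projective alteration $\nu:B'\to B$ over whose generic point $\mathcal K$ is defined. Lemma 3.1 gives a section $\nu^*\omega_G[1]\to\nu^*\Lambda_G$. Take its weight $p$ component, and project away from the term of degree zero. This gives the required lift on $B'$. Pushing forward and applying Bhatt's retraction gives the lift on $B$. ∎

### 3.3. Proof of Theorem C

First, a direct factor $G$ of a product of complex Jacobians $JC_j$ is $p$-linear. Indeed, write $\mathrm{id}_G=\sum h_jf_j$, with $f_j:G\to JC_j$ and $h_j:JC_j\to G$. The maps $f_j$ and $\hat h_j$ define normalized line bundles on $G\times C_j$ and $C_j\times\hat G$. Tensor them, push forward to $G\times\hat G$, and sum over $j$. By Riemann–Roch, the result has $\delta_{\mathcal K}=\pm\mathrm{id}$ and $\mathrm{ch}_i=0$ for $i\ge2$.

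Next take $n=p+1$, $B=\mathbb P^p$ and $L=\mathcal O(-1)$. The terms of $K(T^\vee\to L^\vee)\otimes\mathcal O(-p)$ are sums of line bundles $\mathcal O(-j)$ with $1\le j\le p$, which have no cohomology. So the lift in Proposition 3.2 does not exist. Hence $E^{p+1}/\alpha(\ell)$ is not $p$-linear when $\ell$ is the geometric generic line.

It remains to specialize the variety of Theorem C to this one. On the universal deformation of $E$ over $W(k)[[u]]$, the Hasse invariant has a simple zero. So we may write
$$[p](x)=px\,e_0+ux^pe_1+x^{p^2}e_2$$
in the formal group, with units $e_i\in W(k)[[u,x]]$.

Choose a complete discrete valuation ring of mixed characteristic containing an element $\varepsilon$ with $0<(p-1)v(\varepsilon)<v(p)$, and units $c_0,\dots,c_p$ whose residues are algebraically independent. By Hensel's lemma, each equation $[p](\varepsilon c_i)=0$ has a solution $u_i$ in the maximal ideal. This gives lifts $E_i$ of $E$, with points $\eta_i$ of order $p$.

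The closure of $\langle(\eta_0,\dots,\eta_p)\rangle$ has special fibre of order $p$, and its Lie algebra contains the leading term $(\bar c_0,\dots,\bar c_p)$. So this special fibre is $\alpha(\ell)$ with $\ell$ generic. ∎

## 4. From a universal cycle to the Prym variety

Let $\sigma$ generate the Galois group of $C\to D$, and let $g$ be the genus of $D$. As a Galois module,
$$H_1(C,\mathbb Z)\cong\mathbb Z^2\oplus\mathbb Z[\langle\sigma\rangle]^{2g-2},$$
and $H_1(P,\mathbb Z)$ is its quotient by the invariants. This has two consequences.

* The form $\langle(1-\sigma)a,b\rangle$ on $H_1(P,\mathbb Z)$ is unimodular.
* The composite $\hat P\to JC\to P$ has degree $3^{2g-2}$.

Consider the following condition on $C\to D$.

> **(∗)** There is $\mathcal K\in K_0(P\times P)$ such that the $H^1\otimes H^1$ component of $c_1(\mathcal K)$ is $\pm\langle(1-\sigma^{\pm1})a,b\rangle$, and $\mathrm{ch}(\mathcal K)$ has no component in $H^{i,0}(P)\otimes H^*(P)$ for $i\ge2$.

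If (∗) holds, the unimodular form identifies the second factor with $\hat P$. So **(∗) implies that $P$ is 3-linear.**

### 4.1. The model

We use Artin's model [Ar]. Let $\mathcal A$ be a maximal order on $\mathbb P^2$ in our division algebra. It is Azumaya on $U=\mathbb P^2\setminus D$. Étale locally along $D=\{t=0\}$, it is the stabilizer of the lattice chain
$$M_0=\langle e_1,e_2,e_3\rangle\supset M_1=\langle te_1,e_2,e_3\rangle\supset M_2=\langle te_1,te_2,e_3\rangle .$$
In particular, $\mathcal A$ has finite global dimension. Its radical $\mathfrak r$ along $D$ is an invertible ideal with $\mathcal A/\mathfrak r=\pi_*\mathcal O_C$. The bimodule $\mathfrak r/\mathfrak r^2$ is a line bundle on $C$ twisted by $\sigma^{\pm1}$.

Let $q:X\to\mathbb P^2$ be the closure in $\mathrm{Gr}(3,\mathcal A)$ of the variety of right ideals of rank 3 over $U$. It is smooth. Étale locally along $D$, it is the closure of the generic fibre in $\prod\mathbb P(M_i)$. The tautological right ideal $\mathcal V\subset q^*\mathcal A$ is then the sum of the three tautological line bundles.

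A fibre over $D$ is a reduced union of three surfaces. Up to cyclic symmetry, each is the graph of the rational map
$$[x_1:x_2:x_3]\mapsto([1:0:0],[x_1:x_2:0]).$$
So it is a plane blown up at one point. Write $h$ for the line class and $e$ for the exceptional class. The other two components meet it in curves of classes $e$ and $h-e$. Its normal bundle $N$ and the restriction of $\mathcal V$ are therefore
$$N=\mathcal O(-h),\qquad \mathcal V=\mathcal O(-h)\oplus\mathcal O\oplus\mathcal O(e-h).\tag{1}$$

Let $i:Z\to X$ be the normalization of $q^{-1}(D)$. It is a smooth family $\rho:Z\to C$ of these surfaces. The map $i_*\rho^*:H^1(C)\to H^3(X)$ kills $\pi^*H^1(D)$, because $H^3(\mathbb P^2)=0$. So it defines a homomorphism
$$f:P\to J^3(X).$$

We also need
$$h^{a,b}(X)=0\quad\text{for }|a-b|\ge2.\tag{2}$$
As $X$ is rationally connected, only $h^{3,1}$ needs checking. The kernel of $H^4(X,\mathbb Q)\to H^4(q^{-1}U,\mathbb Q)$ is the image of $H^2(Z,\mathbb Q)$, which is algebraic. The target is $H^2(U)(-1)\oplus H^0(U)(-2)$, and its first summand has weight 5. This proves (2).

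### 4.2. The Euler pairing

**Proposition 4.1.** *If $f$ is induced by a cycle, then (∗) holds.*

*Proof.* Let $A$ be an abelian variety and $w\in K_0(A\times X)$. Put $M(w)=Rq_*(w\otimes\mathcal V)$, a class of right $\mathcal A$-modules on $A\times\mathbb P^2$. Pull it back to $A\times A\times\mathbb P^2$ by the two projections, and define
$$\mathcal K(w)=R\,\mathrm{pr}_{A\times A*}\,R\mathcal Hom_{\mathcal A}\big(M(w)_1,M(w)_2\big).$$
The order $\mathcal A$ has finite global dimension, and $\mathcal A^\vee$ is an invertible bimodule. So Grothendieck duality expresses this class as $\mathrm{pr}_*(w_1^\vee\otimes w_2\otimes\mathcal Q)$ for a fixed $\mathcal Q\in K_0(X\times X)$. Riemann–Roch then gives two facts.

(a) Every Künneth component of $\mathrm{ch}\,\mathcal K(w)$ has first factor of Hodge type $(a,b)$ with $|a-b|\le1$. This is because the same holds for $\mathrm{ch}(w)$, by (2).

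(b) The $H^1\otimes H^1$ component of $c_1(\mathcal K(w))$ depends only on the component of $\mathrm{ch}(w)$ in $H^1(A)\otimes H^*(X)$.

Lift a cycle inducing $f$ to $z\in K_0(P\times X)$, and put $w=z+z^\vee$. The $H^1(P)\otimes H^5(X)$ component of $\mathrm{ch}(z)$ belongs to $\mathrm{ch}_3$, so it cancels in $\mathrm{ch}(w)$. Since $H^1(X)=H^7(X)=0$, the component of $\mathrm{ch}(w)$ in $H^1(P)\otimes H^*(X)$ is exactly $2f$.

Now let $\mathcal P$ be the Poincaré bundle on $JC\times C$. Put $z_0=i_*\rho^*\mathcal P$ and $w_0=z_0+z_0^\vee$. The corresponding component of $\mathrm{ch}(w_0)$ is the pullback of $2f$ to $JC$. By (b), we may use $w_0$ to compute the form attached to $\mathcal K(w)$.

We have $z_0^\vee=-i_*(\rho^*\mathcal P^{-1}\otimes N)$. By (1), the bundle $\mathcal V\otimes N$ is fibrewise
$$\mathcal O(-2h)\oplus\mathcal O(-h)\oplus\mathcal O(e-2h),$$
which is acyclic. Hence $M(z_0^\vee)=0$. Among the summands of $\mathcal V$, only $\mathcal O$ has cohomology. So $M(w_0)$ is the $\mathcal A/\mathfrak r$-module $\mathcal P\otimes\mathcal N$, for a line bundle $\mathcal N$ on $C$.

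For two line bundles $\mathcal F,\mathcal F'$ on $C$, the resolution $\mathfrak r\to\mathcal A$ of $\mathcal A/\mathfrak r$ gives
$$[R\mathcal Hom_{\mathcal A}(\mathcal F,\mathcal F')]=[\mathcal F^\vee\otimes\mathcal F']-[(\mathcal F\otimes\mathfrak r/\mathfrak r^2)^\vee\otimes\mathcal F'].$$
The same formula holds in families. Riemann–Roch on $C$ now shows that the $H^1\otimes H^1$ component of $c_1(\mathcal K(w_0))$ is $\pm\langle(1-\sigma^{\pm1})a,b\rangle$. Together with (a), this proves (∗). ∎

### 4.3. Reduction to quintics

The space of pairs $C\to D$ of a given degree is irreducible, because the monodromy of plane curves surjects onto $\mathrm{Sp}_{2g}(\mathbb F_3)$ [Be]. If (∗) holds for a very general pair, it holds for the geometric generic pair. By extending $\mathcal K$, it then holds for every pair.

**Lemma 4.2.** *If (∗) holds for a very general pair of some degree $d>5$, then it holds for every pair of degree 5.*

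*Proof.* Let $C_5\to D_5$ be a pair of degree 5, with Prym variety $P_5$. Add to $D_5$ a general curve of degree $d-5$, and extend the cover trivially over it. Smooth the resulting nodal plane curve; the étale cover deforms with it. After a finite base change, a class $\mathcal K$ as in (∗) exists over the punctured base.

The Prym varieties $P_t$ extend to a semiabelian scheme. Let $P_0$ be its special fibre and $A$ the abelian quotient of $P_0$. In the limit mixed Hodge structure on $H_1(P_t)$ we have $H_1(P_0)=W_{-1}$ and $H_1(A)=\mathrm{Gr}^W_{-1}$.

Extend $\mathcal K$ and restrict it to $P_0\times P_0$. This is a torus torsor over $A\times A$, so the restriction comes from a class $\mathcal K_A\in K_0(A\times A)$. As a multilinear form on $H_1$, the class $\mathrm{ch}(\mathcal K_A)$ is induced by the restriction of $\mathrm{ch}(\mathcal K)$ to $W_{-1}$.

After complex conjugation, the vanishing in (∗) says the following. For $i\ge2$, the component of $\mathrm{ch}(\mathcal K)$ in $H^i\otimes H^*$ kills $\wedge^iF^0H_1(P_t)$. This tensor is monodromy invariant, so the statement also holds for the limit Hodge filtration. It therefore holds for $\mathcal K_A$.

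Finally, pull $\mathcal K_A$ back along the natural map $P_5\to A$. The intersection form of $C_t$ induces that of $C_5$, so the pullback satisfies (∗). ∎

## 5. The Prym variety of a quintic modulo 3

From now on $p=3$, $k=\overline{\mathbb F}_3$, and $E$ is the supersingular curve $s^2=\xi^3-\xi$. For distinct $a_1,\dots,a_{10}$, put
$$L(a)=\{(w_ir(a_i))_i:\deg r\le4\},\qquad w_i^{-2}=\prod_{j\ne i}(a_i-a_j),$$
where $r$ runs over polynomials. This is a Lagrangian subspace of $\mathrm{Lie}\,E^{10}$ for the standard quadratic form. The signs of the $w_i$ do not affect the isomorphism class of $E^{10}/\alpha(L(a))$.

**Proposition 5.1.** *There is a pair $C\to D$ of degree 5 in characteristic zero whose Prym variety specializes to $E^{10}/\alpha(L(a))$, with the $a_i$ algebraically independent over $k$.*

Let $Q=xz-y^2$, and parametrize this conic by $(1,\tau,\tau^2)$.

**Lemma 5.2.** *Over some algebraically closed field $\kappa\supset k$, there is a smooth ordinary plane quintic $D_0$ with a logarithmic differential $\omega$ cut out by $Q$, whose ten zeros have algebraically independent $\tau$-coordinates.*

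*Proof.* Write
$$\mathrm{Tr}\Big(\sum c_{a,b,c}x^ay^bz^c\Big)=\sum c_{3a+2,3b+2,3c+2}^{1/3}\,x^ay^bz^c .$$
Differentials on a smooth quintic $F=0$ correspond to quadratic forms $R$, and the Cartier operator is $R\mapsto\mathrm{Tr}(RF^2)$ [SV]. Consider the variety $\Sigma$ of quintic forms with $\mathrm{Tr}(QF^2)\equiv0\pmod Q$.

Fix the binary form $b=F|_Q$ of degree 10, and write $F=F_b+QG$. Since $\mathrm{Tr}(Q^3G^2)=Q\,\mathrm{Tr}(G^2)$, the condition becomes
$$\mathrm{Tr}(QF_b^2)+2\,\mathrm{Tr}(Q^2F_bG)\equiv0\pmod Q .$$
After cubing coefficients, these are five affine-linear equations in $G$. Using $Q^2=x^2z^2+xy^2z+y^4$, one finds that their linear parts are twice the coefficients of $\tau^2,\tau^5,\tau^8,\tau^{11},\tau^{14}$ in $b\cdot G|_Q$. Over the open set of forms $b$ where these five functionals are independent, $\Sigma$ is an affine-space bundle $\Sigma^\circ$.

It suffices to find one smooth ordinary member of $\Sigma^\circ$. For general $c\in k$, take
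$$F=x^5+z^5+ay^5+cx^2yz^2,\qquad a=-c-c^{-1}.$$
This curve is smooth, since $a\ne0$ and $a\ne c^5$. With coefficients cubed, the Cartier operator is
$$x^2\mapsto2a\,yz,\qquad z^2\mapsto2a\,xy,\qquad xy\mapsto2c\,x^2,\qquad yz\mapsto2c\,z^2,$$
$$xz\mapsto c^2xz,\qquad y^2\mapsto2xz+2ac\,y^2 .$$
It is invertible, and it sends $Q$ to $(c^2+1)Q$. Finally $b=1-c^{-1}\tau^5+\tau^{10}$, and the choices $G|_Q=\tau^2,1,\tau^3,\tau^6,\tau^4$ show that the five functionals are independent.

Take for $D_0$ the geometric generic member of $\Sigma^\circ$. A nonzero multiple of $Q$ is fixed by the Cartier operator, and so is logarithmic. ∎

*Proof of Proposition 5.1.* Lift $D_0$ to a plane quintic $\mathcal D$ over $W(\kappa)$. Let $R_0$ be a finite extension of $W(\kappa)$ over which all 3-torsion line bundles on $\mathcal D$ are defined. We also require that $R_0$ contain a primitive cube root of unity $\zeta$ and the element $\varepsilon=\sqrt{\zeta-1}$.

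Each 3-torsion line bundle $\beta$ on $\mathcal D$ gives a logarithmic form $\omega_\beta$ on $D_0$. All logarithmic forms arise in this way. They span $H^0(D_0,\Omega^1)$, because $D_0$ is ordinary. Choose $\eta$ with $\omega_\eta=\omega$, and let $C\to D$ be the generic fibre of the associated $\mu_3$-torsor.

**Step 1: the stable model.** This is the simplest case of Raynaud's analysis [Ra]. Locally the torsor is $y^3=\phi$, with $d\log\bar\phi=\omega$. Away from the zeros $x_1,\dots,x_{10}$ of $\omega$, the function $\phi$ is an étale coordinate and the torsor is smooth over $R_0$.

At $x_i$ we apply the Morse lemma. After enlarging $R_0$, the torsor is $y^3=1+z^2$ in an étale coordinate $z$. The substitution $y=1+\varepsilon^2\xi$, $z=\varepsilon^3s$ gives
$$s^2=\xi(\xi-1)(\xi-1-\zeta),$$
which reduces to $E$.

The corresponding weighted blow-ups produce a semistable model $\mathcal C$. Its special fibre consists of a smooth curve $D'$, purely inseparable over $D_0$, and ten tails isomorphic to $E$, attached at their origins. Each node has equation
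$$uv=\varepsilon,\qquad u=z/(y-1),\quad v=\xi/s .$$
Off the tails we have $z\equiv u^3\pmod 3$.

Thus $JC$ has good reduction $JD'\times E^{10}$, and $P$ has good reduction $P_0$. The factor $JD'$ is the image of $JD_0$, so it maps to zero in $P_0$. Hence $P_0=E^{10}/H$ for a finite subgroup scheme $H$. The composite $\hat P_0\to E^{10}\to P_0$ has degree $3^{10}$, and its two factors are dual to each other. So $H$ has order $3^5$.

**Step 2: tangent vectors to $H$.** Let $\beta$ be a 3-torsion line bundle, and write $\omega_\beta=c_i\,dz$ at $x_i$. Use the class of $1/v$ as a basis of $\mathrm{Lie}\,E=H^1(E,\mathcal O)$. We claim that
$$(c_1^{1/3},\dots,c_{10}^{1/3})\in\mathrm{Lie}\,H.\tag{3}$$

Let $R=R_0[\varpi]$, where $\varpi^3$ is a uniformizer of $R_0$. Every element of $R_0$ is a cube in $R/3$, and $(\varepsilon\varpi)^3$ divides 3. Let $\mathcal C^\circ\subset\mathcal C_R$ be the complement of the tails.

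Choose local generators $e_\alpha$ of $\beta$, and write $e_\alpha^3=g_\alpha$ using a trivialization of $\beta^3$. The étale coordinate $\phi$ is a cube on $\mathcal C^\circ$. It follows that, locally on $\mathcal C^\circ$, we can write $g_\alpha\equiv h_\alpha^3\pmod3$. As $\mathcal C^\circ$ is smooth over $R$, such cube roots are unique modulo $\varepsilon\varpi$. So the sections $e_\alpha/h_\alpha$ glue to a trivialization of $\pi^*\beta$ on $\mathcal C^\circ$ modulo $\varepsilon\varpi$.

Now let $e$ be a generator of $\beta$ at $x_i$, with $e^3=\sum g_nz^n$ and $\bar g_1/\bar g_0=c_i$. Since $z\equiv u^3$, the cube root in question is $h(u)=\sum g_n^{1/3}u^n$, with roots taken modulo 3. This is a unit in the completed local ring of the node. So the trivialization extends formally across the node.

The section $e$ trivializes $\pi^*\beta$ along the whole tail. On the punctured neighbourhood of the origin of the tail, the two trivializations differ by
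$$h(\varepsilon/v)\equiv h(0)\,\big(1+\varepsilon c_i^{1/3}/v\big)\pmod{\varepsilon\varpi}.$$
Hence $\pi^*\beta$ is trivial modulo $\varepsilon$, and its leading term in $\mathrm{Lie}(JD'\times E^{10})$ is $\pm(0;c_1^{1/3},\dots,c_{10}^{1/3})$. Since $\pi^*\beta$ maps to zero in $P$, this proves (3).

**Step 3: identification of $H$.** Differentials on $D_0$ are given by quadrics, and the $x_i$ lie on $Q$. So the vectors $(c_i)$ span a space of the form
$$\{(b_ir(\tau(x_i)))_i:\deg r\le4\},\qquad b_i\neq0 .$$
This space is isotropic, by the residue theorem applied to $\omega_\beta\omega_{\beta'}/\omega$. Isotropy forces $b_i^2\prod_{j\ne i}(\tau(x_i)-\tau(x_j))$ to be independent of $i$.

Taking cube roots, we find $\mathrm{Lie}\,H\supset L(a)$, where $a_i=\tau(x_i)^{1/3}$. Since $L(a)$ has dimension 5 and $H$ has order $3^5$, we conclude that $H=\alpha(L(a))$. ∎

## 6. The obstruction does not vanish

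**Proposition 6.1.** *If $a_1,\dots,a_{10}$ are algebraically independent over $k$, then $E^{10}/\alpha(L(a))$ is not 3-linear.*

### 6.1. Specialization to $\mathbb P^3\times\mathbb P^3$

Write $T=U_1\oplus U_2$ for the decomposition into the first and last five coordinates. Take
$$a=\big(tx_1,\dots,tx_5,\ (ty_1)^{-1},\dots,(ty_5)^{-1}\big)$$
with $t,x_i,y_i$ independent, and let $t\to0$.

The vector $(w_ia_i^j)_i$ has order $t^{1/2+j}$ in $U_1$ and order $t^{9/2-j}$ in $U_2$. So the limit of $L(a)$ contains an isotropic plane $n_1\subset U_1$, coming from $j=0,1$. It also contains an isotropic plane $n_2\subset U_2$, coming from $j=3,4$.

Explicitly, the vectors
$$\Big(x_i^j\prod_{l\ne i}(x_i-x_l)^{-1/2}\Big)_{1\le i\le5}$$
span $n_1$ for $j=0,1$, and span $m_1=n_1^\perp$ for $j=0,1,2$. The five coordinate functionals on $m_1$ lie on a unique conic, where they have parameters $x_i$. The functional with kernel $n_1$ has parameter $\infty$. So $n_1$ determines $(x_i)$ up to affine transformations, and therefore depends on three parameters.

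The variety of isotropic planes in $U_1$ is $\mathbb P^3$, so $n_1$ is a generic point of it. The same holds, independently, for $n_2$.

On $B=\mathbb P^3\times\mathbb P^3$, let $n_i\subset m_i=n_i^\perp\subset U_i$ now denote the tautological bundles. There are exact sequences
$$0\to n_i\to m_i\xrightarrow{\varphi_i}\mathcal O\to0,\tag{4}$$
normalized so that the quadratic form is $\varphi_1^2$ on $m_1$ and $-\varphi_2^2$ on $m_2$. Up to the sign of $\varphi_2$, the only Lagrangian containing $n_1\oplus n_2$ is
$$L=\ker(\varphi_1+\varphi_2:m_1\oplus m_2\to\mathcal O).$$
So $L(a)$ specializes to the generic fibre of $L$. It suffices to show that the lift in Proposition 3.2 does not exist for this $L$.

### 6.2. Cohomology on $\mathbb P^3$

Drop the index $i$. Identify $U$ with the primitive part of $\wedge^2k^4$, for a symplectic form on $k^4$. Over $[v]\in\mathbb P^3$, the fibre of $n$ is $v\wedge v^\perp$, and the fibre of $m$ is the projection of $v\wedge k^4$. Thus $m\cong T_{\mathbb P^3}(-2)$:
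$$0\to\mathcal O(-2)\to\mathcal O(-1)^4\to m\to0 .\tag{5}$$
So $m$ is acyclic. By (4), the cohomology of $n$ is one-dimensional, spanned by the extension class $\epsilon\in H^1(n)$.

Sequences (4) and (5) also give $H^1(n(-3))=0$ and $H^2(n(-6))=0$. Pulling (5) back by Frobenius and tensoring with $n$, we obtain
$$H^1(\mathbb P^3,F^*m\otimes n)=0 .$$
The Künneth formula then gives
$$H^2(B,F^*m_i\otimes n_1\otimes n_2)=0\quad(i=1,2),\tag{6}$$
whereas $\epsilon_1\epsilon_2\in H^2(B,n_1\otimes n_2)$ is nonzero.

### 6.3. Proof of Proposition 6.1

Identify $T$ with $T^\vee$. The surjections $L\to m_i$ give subbundles $m_i^\vee\subset L^\vee$. These meet in the trivial line bundle $\mathcal O$ spanned by $\varphi_1|_L$.

The complex $K=K(T\to L^\vee)$ has subcomplexes
$$K_i=K(U_i\to m_i^\vee),\qquad K'=K(m_1\oplus m_2\to\mathcal O),\qquad K_i'=K(m_i\to\mathcal O),$$
and $K_i'\subset K_i\cap K'$. Both $K$ and $K'$ have $\mathcal H^{-2}=\wedge^3L$.

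Since $n_i$ has rank 2, we have $K_i\simeq S^3m_i^\vee$ and $K_i'\simeq\mathcal O$. So there are canonical partial lifts $s_i:F^*m_i^\vee\to K$. The restriction of $s_i$ to $\mathcal O$ is the map $\mathcal O\simeq K_i'\to K$. The difference of these two restrictions is a class
$$\delta\in H^2(B,\wedge^3L).$$

Suppose that a lift $s:F^*L^\vee\to K$ exists. Then each $s-s_i$ is a class in $H^2(B,F^*m_i\otimes\wedge^3L)$, and $\delta$ is the difference of their images. By (6), it follows that
$$r_*\delta=0\quad\text{for every map }r:\wedge^3L\to n_1\otimes n_2.\tag{7}$$

On the other hand, the cone of $\delta:\mathcal O\to\wedge^3L[2]$ is the quotient complex $K'/(K_1'\oplus K_2')$. So, up to sign, $\delta$ is the class of the exact sequence
$$0\to\wedge^3L\to(\wedge^2m_1\otimes m_2)\oplus(m_1\otimes\wedge^2m_2)\to m_1\otimes m_2\to\mathcal O\to0 .$$
The middle map is induced by the contractions $\wedge^2m_i\to n_i$ with $\varphi_i$. These contractions map this sequence to
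$$0\to n_1\otimes n_2\to(n_1\otimes m_2)\oplus(m_1\otimes n_2)\to m_1\otimes m_2\to\mathcal O\to0,$$
whose class is $\pm\epsilon_1\epsilon_2$. For the induced map $r$ on the left-hand terms, we get $r_*\delta=\pm\epsilon_1\epsilon_2\ne0$. This contradicts (7). ∎

## 7. Proof of Theorem A

By Propositions 5.1 and 6.1 and specialization, some pair of degree 5 has a Prym variety that is not 3-linear. By §4.3, condition (∗) then fails for a very general pair of each degree $d\ge5$. By Proposition 4.1, the map $f:P\to J^3(X)$ is not induced by a cycle. So $X$ has no universal cycle, since its pullback along $f$ would induce $f$.

Let $Y$ be stably birational to $X$. After multiplying by projective spaces, there are correspondences $\Gamma$ from $X$ to $Y$ and $\Gamma'$ from $Y$ to $X$ such that
$$\Gamma'\circ\Gamma=\Delta_X+W,$$
where $W$ is supported on $X'\times X$ for a proper closed subset $X'\subset X$ [V26, §3].

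The action $W^*$ on $J^3(X)$ factors through Gysin maps from the Picard varieties of resolved divisors of $X$. These Gysin maps are induced by Poincaré divisors, so $W^*$ is induced by a cycle. If $\Gamma'^*\circ f$ were zero, then $f=-W^*\circ f$ would be induced by a cycle. Hence there is a nonzero homomorphism $P\to J^3(Y)$.

It remains to see that $P$ is simple. For $d\ge5$, the monodromy of plane curves has finite index in the mapping class group [Sa]. By [Lo], its action on $H_1(P)$ is therefore that of an arithmetic subgroup of $U(g-1,g-1)$ over $\mathbb Q(\zeta)$. Every finite-index subgroup of this group acts irreducibly on $H_1(P,\mathbb Q)$. So the very general $P$ is simple, and the homomorphism $P\to J^3(Y)$ has finite kernel. ∎
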